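# The long-time Boltzmann–Grad limit in smooth domains with isotropic walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** Le Bihan derived the Boltzmann equation for hard spheres in a flat slab with isotropic random reflection, for a short time. We remove both restrictions. The limit holds in every $C^2$ domain, on every time interval on which the Boltzmann solution has a Gaussian bound.

## 1. The result

Let $\Omega$ be an open subset of a flat three-dimensional torus, with $C^2$ boundary. This covers the slab $(0,1)\times\mathbb T^2$ and all bounded $C^2$ domains of $\mathbb R^3$, convex or not. Let $\mathbf n$ be the inner unit normal, extended to a $C^1$ field.

Consider $N$ hard spheres of diameter $\epsilon$, with $N\epsilon^2=1$ and centres in $\overline\Omega$. A centre that reaches $\partial\Omega$ with velocity $v$ leaves with velocity $|v|\vartheta$, where $\vartheta\in\mathbb S^2$ has law $\pi^{-1}(\vartheta\cdot\mathbf n)_+d\vartheta$. This is the wall law of [LB]. The initial density is
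$$\mathcal Z_N^{-1}f_0^{\otimes N}\prod_{i<j}\mathbf 1_{|x_i-x_j|>\epsilon},$$
and $f_N^{(k)}(t)$ is the $k$-th marginal at time $t$.

Let $S(t)$ be the one-particle transport semigroup with this wall law. Put $b=((v_*-v)\cdot\omega)_+$, $v'=v+b\omega$ and $v_*'=v_*-b\omega$. Extending functions by zero outside $\Omega$, define
$$Q_\epsilon(g)(x,v)=\int b\,\big[g(x,v')g(x+\epsilon\omega,v_*')-g(x,v)g(x-\epsilon\omega,v_*)\big]d\omega\,dv_* .$$
The Boltzmann equation with isotropic reflection is
$$f(t)=S(t)f_0+\int_0^tS(t-s)Q_0(f(s))\,ds.\tag{1}$$

**Theorem.** *Let $f_0$ be a probability density and let $T<\infty$ be arbitrary. Suppose that (1) has a measurable solution on $[0,T]$ with $0\le f\le A_0e^{-2\beta|v|^2}$ for some $A_0,\beta>0$. Then for every $k$,*
$$\lim_{N\to\infty}\ \sup_{0\le t\le T}\big\|f_N^{(k)}(t)-f(t)^{\otimes k}\big\|_{L^1}=0 .$$

The hypothesis holds for a short time for every Gaussian-bounded $f_0$. It holds for any prescribed $T$ if $f_0$ is close enough to a centred Maxwellian in the weighted supremum norm. Both facts follow from (2) below.

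### Previous results

With walls, the derivations I know are limited to Lanford's short time [La] and to special shapes. Le Bihan [LB] treats the present wall law in the slab, for continuous data, and leaves general domains open. For specular reflection, Dolmaire [Do] treats the half-space, and Dolmaire and Saffirio [DS] report on the disk.

Deng, Hani and Ma reached the whole regular lifespan of the Boltzmann solution in $\mathbb R^d$ and on tori [DHM1, DHM2]; see also [H]. This was extended to short-range potentials in [OA] and [DJW]. None of these settings has a boundary.

### What is new

The theorem removes both the time restriction and the geometric restriction of [LB], and it needs no continuity of the data. To my knowledge it is the first long-time derivation of the nonlinear Boltzmann equation in a domain with a wall. For general $\Omega$ it is new even for short times.

We obtain no rate. As in [DHM1], the data are chaotic and the convergence is in $L^1$, whereas [LB] allows non-product data and proves locally uniform convergence of observables. Specular and thermal walls are not treated.

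### Method and credit

We use the correlation errors of [PS1]. Following [DHM1], we expand only these errors through successive time layers. The single energy budget in §4 and the exposure of disjoint families in §6 have counterparts in [OA].

A wall destroys translation invariance, so we work only in backward BBGKY coordinates. Two new steps make this possible.

- We delete close pairs with nearly equal velocities. With high probability this never happens in the gas. Together with a virial estimate (compare [De]), it keeps the particles of a pseudo-trajectory apart at most times.
- Two spheres at distance $O(\epsilon)$ from the wall can recollide with probability of order one. We prove that they nevertheless leave with diffuse velocities (Lemma 5).

## 2. An auxiliary process and its pseudo-trajectories

Throughout, $\epsilon$ is small and constants do not depend on it. *Polylogarithmic* means bounded by a fixed power of $\log N$. A *shock* is a collision or a reflection.

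We generate reflections as $\vartheta=(\mathbf n+\vartheta')/|\mathbf n+\vartheta'|$, with independent uniform $\vartheta'\in\mathbb S^2$, called the *wall noise*. By the interior ball condition, a reflection is followed with probability at least $1/2$ by a chord of length at least $c$. So the number of reflections of a single particle along a path of bounded length has uniformly bounded mean.

The $m$-sphere process is almost surely defined for almost every initial state, by the classical argument [CIP, §4.2]. The chain of successive shocks preserves the flux measure on the boundary of phase space. This measure is finite at bounded energy and does not charge grazing or simultaneous shocks. By Poincaré recurrence the flight times are not summable. The process preserves energy and Lebesgue measure, and its time reversal is the same process with reversed velocities.

Fix the scales
$$D=\epsilon^{0.98},\qquad w_0=\epsilon^{0.45},\qquad R=\epsilon^{-0.01},\qquad t_*=\epsilon^{0.99}.$$
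A pair is *tight* if $|x_i-x_j|\le D$ and $|v_i-v_j|\le w_0$. In the *auxiliary process*, each ordered pair $(i,j)$ has an independent Poisson clock of rate $R$. If the clock rings while the pair is tight, $j$ deletes $i$. The correlation functions $F_m(t)$ of this process are defined by
$$\mathbb E\sum\psi(z_{i_1}(t),\dots,z_{i_m}(t))=N^m\int\psi F_m(t),$$
where the sum runs over ordered tuples of distinct surviving particles.

A *pseudo-trajectory* starts from $k$ roots at time $s$ and runs down to a time $t<s$. We reverse all velocities, so that it follows the usual dynamics in the direction of construction. At a *vertex*, a parent $(x,v)$ receives a child in one of two ways.

- **Ordinary vertex.** The child is $(x+\epsilon\omega,v_*)$, with signed weight $(v-v_*)\cdot\omega\,d\omega\,dv_*dt$. If the weight is positive, the two spheres collide at once.
- **Deletion vertex.** The child is $(x+Dy,v_*)$ with $|y|<1$, and the weight is $-RND^3\mathbf 1_{|v-v_*|\le w_0}\,dy\,dv_*dt$. Note that $RND^3=\epsilon^{0.93}$.

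There is also a factor $e^{-RU}$, where $U$ is the time integral of the number of ordered tight pairs. If a child lies outside $\Omega$, or two spheres overlap, the pseudo-trajectory is *inadmissible* and has weight zero.

Let $\mathcal B_{k,m}(s-t)\psi$ be the weighted integral of $\psi$ over pseudo-trajectories ending with $m$ particles, averaged over the wall noise. Here $\psi$ is evaluated at the final configuration, with velocities reversed back. Let $|\mathcal B|_{k,m}$ be the same operator with absolute weights.

## 3. The Enskog equation

**Lemma 1.** *Equation (1) with $Q_\epsilon$ in place of $Q_0$ has a solution $g$ on $[0,T]$ with $0\le g\le Ae^{-\beta|v|^2}$, where $A$ is independent of $\epsilon$. Moreover $\sup_t\|g(t)-f(t)\|_{L^1}\to0$.*

*Proof.* We pass from $L^1$ to $L^\infty$ by iterating Duhamel's formula, in the spirit of [G]. Put $M_t=e^{-(2-t/T)\beta|v|^2}$ and $u=g/M_t$. The semigroup $S$ is positive, contracts $L^1$ and $L^\infty$, and commutes with functions of $|v|$. For $s<t$,
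$$\langle v\rangle\frac{M_s}{M_t}\le \frac C{\sqrt{t-s}},\qquad \int_0^t\langle v\rangle\frac{M_s}{M_t}ds\le\frac C{\langle v\rangle}.\tag{2}$$
The contraction principle therefore gives a solution on a time step depending only on $\|u\|_\infty$, during which this norm at most doubles. The solution is nonnegative, as one sees by treating the loss term as a damping.

It suffices to find $A_2\ge A_0$ with the following property: for each $A\ge A_0$ and small $\epsilon$, the bound $u\le A$ on $[0,T']$ implies $u\le A_2$ there. One then takes $A=2A_2$. All limits below are uniform in $T'\le T$.

*Step 1.* Let $y=\|g-f\|_{L^1}$. Translations are continuous in $L^1$, so $Q_\epsilon(f)\to Q_0(f)$ in $L^1_{t,x,v}$. For each $r\ge1$,
$$y(t)\le o(1)+C_A\int_0^t\big(ry(s)+e^{-\beta r^2/2}\big)ds .$$
Apply Gronwall's lemma, then let $\epsilon\to0$ and $r\to\infty$. This gives $\sup y\to0$. Thus $h=(u-A_0)_+$ is bounded and tends to zero in $L^2_{\rm loc}$.

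*Step 2.* We claim that the bounded function
$$\phi_r(s,x)=\sup_{|v|\le r}\int bM_s(v_*)\big[h(s,x,v')+h(s,x+\epsilon\omega,v_*')\big]d\omega\,dv_*$$
tends to zero in $L^1_{s,x}$. We may restrict $v_*$ to a ball, and hence restrict $h$ to bounded velocities.

The first term is at most $C\int h(v')|v-v'|^{-1}dv'\le C\|h\|_{L^2_v}$. For fixed $\omega$, the second is at most $C\sup_p\mathcal Rh(s,x+\epsilon\omega;\omega,p)$, where $\mathcal Rh$ is the integral of $h$ over the velocity plane $\{v\cdot\omega=p\}$. Plancherel's formula in $\mathbb R^3$ and the bounded support give
$$\int\sup_p|\mathcal Rh|^2d\omega\le C\iint|\partial_p\mathcal Rh|^2dp\,d\omega= C'\|h\|_{L^2_v}^2 .$$
The shift $\epsilon\omega$ disappears on integrating in $x$. The claim follows.

*Step 3.* Since $u'u_*'\le A_0^2+A(h'+h_*')$, for $|v|\le r$ we have
$$u(t)\le A_1+A\int_0^tS(t-s)\phi_r(s)ds,\qquad A_1=A_0+CA_0^2 .$$
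For a function $\phi(x)\ge0$ we have $S(t)\phi(x,v)=\mathbb E\phi(Y(t|v|))$. Here $Y$ is the unit-speed reflected path from $x$ in direction $-v/|v|$. If this direction is uniform, each flight of $Y$ has a direction with bounded density. Polar coordinates give
$$\int_{|v|\le r}S(t)\phi\,dv\le\frac{C_r}t\sup_{y}\int_{|x-y|\le rT}\frac{\phi(x)}{|x-y|^2}dx\le\frac{C_r}{t}\|\phi\|_{L^4}.$$
For small $t$ we use the bound $C_r\|\phi\|_\infty$ instead. Hence $h_1=(u-A_1)_+$ satisfies $\sup_{t,x}\int_{|v|\le r}h_1dv\to0$ for every $r$.

*Step 4.* Now use $u'u_*'\le A_1\|u(s)\|_\infty+Ah_1(s,x,v')$. By Step 3, the last term contributes $o(1)$ to $u$ for $|v|\le r$. By (2), it contributes at most $CA^2/r$ for $|v|>r$. Thus
$$\|u(t)\|_\infty\le A_0+1+CA_1\int_0^t(t-s)^{-1/2}\|u(s)\|_\infty ds .$$
The singular Gronwall inequality gives a bound $A_2$ independent of $A$. ∎

Iterate Duhamel's formula for $g$ over a time step small in terms of $A$ and $\beta$. By Lanford's estimate, the resulting series converges absolutely. Its terms are trees of *ghosts*. These are particles that have only ordinary vertices, are reflected by the wall, and ignore all other particles except for the collision at a vertex.

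## 4. The layered expansion

Let $\tau=T/L$ and $t_\ell=\ell\tau$, where the large integer $L$ is fixed below. We call the $t_\ell$ *grid times* and $[t_\ell,t_{\ell+1}]$ *layer $\ell$*. Set $\Lambda_L=\lceil\log N\rceil$ and $\Lambda_\ell=\Lambda_{\ell+1}^{10}$.

Define truncated correlation functions by $G_m(0)=F_m(0)$ and
$$G_k(s)=\sum_{m=k}^{\Lambda_\ell}\mathcal B_{k,m}(s-t_\ell)G_m(t_\ell),\qquad s\in[t_\ell,t_{\ell+1}],\quad k\le\Lambda_{\ell+1}.\tag{3}$$
For a set $I$ of particles, write $G_I$ for $G_{|I|}$ at their states, with $G_\emptyset=1$. The correlation errors are
$$E_H=\sum_{I\subset H}(-1)^{|H\setminus I|}G_I\,g^{\otimes(H\setminus I)},\qquad\text{so that}\qquad G_I=\sum_{H\subset I}E_H\,g^{\otimes(I\setminus H)}.\tag{4}$$
An element of $H$ is *isolated* if it is farther than $2\epsilon$ from all the others.

**Lemma 2.** *If $|H|\le\Lambda_0$ and $H$ has $m$ isolated elements, then*
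$$|E_H(0)|\le C^{|H|}\epsilon^{m/6}\prod_{i\in H}e^{-\beta|v_i|^2}.$$

*Proof.* Let $H=\{1,\dots,h\}$. Take independent points $y_1,\dots,y_N$ with density $\rho_0=\int f_0dv$, and independent uniform labels $a_1,\dots,a_h\in\{1,\dots,N\}$. Then
$$F_I(0)=f_0^{\otimes I}\mathcal Z_N^{-1}\,\mathbb P\big((a_i)_{i\in I}\text{ are distinct, and }(x_i)_{i\in I},(y_i)_{i\notin I}\text{ are }\epsilon\text{-separated}\big).$$
Let $\mathcal Z_j$ be the probability that $j$ of the $y$'s are separated. Then $\mathcal Z_{j+1}\ge(1-CN\epsilon^3)\mathcal Z_j\ge\mathcal Z_j/2$. Condition on $y_{h+1},\dots,y_N$ being separated. The prefactor becomes $\mathcal Z_{N-h}/\mathcal Z_N\le2^h$, and any $j$ of the $y$'s have joint density at most $(2\|\rho_0\|_\infty)^j$.

The alternating sum over $I$ of the indicators is at most $2^h$ in absolute value. It vanishes unless each isolated $i$ has one of three coincidences with some $j\ne i$:

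1. $a_i=a_j$;
2. $y_i$ is within $\epsilon$ of $x_j$ or $y_j$;
3. $y_j\in B(x_i,\epsilon)$.

One type occurs at least $m/3$ times. For the first two types, reveal the variables with indices $1,\dots,h$ in order. At least $m/6$ of them have a coincidence with something already revealed, and each does so with conditional probability at most $C\epsilon$. For the third type, the balls are disjoint, so they contain distinct $y_j$. In all cases the probability is at most $C^h\epsilon^{m/6}$. ∎

**Proposition 3.** *For suitable $L$ and $\Gamma$ the following hold.*

*(a) Let $s\in[t_\ell,t_{\ell+1}]$, $1\le k\le m\le\Lambda_\ell$ and $\mathcal E_0=\sum_{i\le k}|v_i|^2$. Then almost everywhere*
$$|\mathcal B|_{k,m}(s-t_\ell)|G_m(t_\ell)|\le\Gamma^k2^{-m}e^{-\beta\mathcal E_0/8}.$$

*(b) For each fixed $H\neq\emptyset$, $\sup_{s\le T}\|E_H(s)\|_{L^1}\to0$.*

The proof occupies the rest of §4, §5 and §6. In these sections, "before" and "after" refer to the direction of construction, that is, to decreasing physical time.

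### Cancellation in one layer

Insert (3) and the ghost series into the definition of $E_H(s)$. Each root $i\in H$ carries a *tree* of descendants, with its own vertex parameters and wall noise. The trees with $i\in I$ are *real* and together form one pseudo-trajectory. The others are ghosts.

Fix all these parameters, and consider the sets $I$ for which the construction is admissible. Call a tree *free* if:

- all its vertices are ordinary;
- its particles are never tight, and never touch or overlap, except for the contact of parent and child at a vertex;
- it stays at distance greater than $D$ from all other trees.

Suppose that the trees have at most $\Lambda_\ell$ particles in total, so that the cutoff in (3) is inactive. Switching a free tree between real and ghost changes no trajectory, no weight, and no tree's freeness. The admissible sets $I$ therefore fall into classes within which only the types of the free trees vary.

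Represent each class by making all its free trees real. Let $Y$ be the set of real particles at time $t_\ell$. By (4), the alternating sum over the class replaces the factor $G_Y(t_\ell)$ by
$$\sum_{\substack{H'\subset Y\\ H'\text{ meets every free tree}}}E_{H'}(t_\ell)\,g(t_\ell)^{\otimes(Y\setminus H')}.$$
If there are more than $\Lambda_\ell$ particles, we expand each term by (4) without using any cancellation. We then take absolute values and repeat the procedure on $E_{H'}(t_\ell)$.

### Histories

This bounds the quantities in Proposition 3 by integrals over *histories*. A history starts with $k$ roots, each real or ghost. At each grid time $t_\ell$, a set $H_\ell$ of at most $\Lambda_\ell$ real particles continues. Each of them becomes the real or ghost root of a tree in the next layer. All other particles stop and contribute a factor $g(t_\ell)$. At time zero, $H_0$ contributes $|E_{H_0}(0)|$.

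The cancellation gives the following property.

> **(P)** If layer $\ell$ has at most $\Lambda_\ell$ particles, each of its free trees meets $H_\ell$.

For part (b), (P) holds in all layers. For part (a), it holds in all layers but the first.

Let $n$ be the total number of particles of a history. Let $\mathcal E=\mathcal E_0+\sum|v_*|^2$, and let $m_0$ be the number of isolated elements of $H_0$. Let $\Pi$ be the product, over all vertices, of $\langle v\rangle$ for the parent.

Give the *mark* of a vertex the following probability law. The vertex is of deletion type with probability $\epsilon^{1/2}$, the variable $\omega$ or $y$ is uniform, and $v_*$ has density $ce^{-\beta|v_*|^2/2}$. Let $\mathbb Q$ be the product of these laws, the law of the wall noise, Lebesgue measure on vertex times, and counting measure on discrete choices.

By energy conservation, the squared final speeds of all particles sum to $\mathcal E$. Lemmas 1 and 2 then bound the weight of a history by
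$$C^ne^{-\beta\mathcal E_0/8}\,\epsilon^{m_0/6}e^{-RU-\beta\mathcal E/4}\,\Pi\,d\mathbb Q.\tag{5}$$

Fix the *sizes*, meaning the numbers $j_\ell$ of vertices and $n_\ell$ of particles in each layer. For $\alpha=1,2$,
$$\int e^{-\beta\mathcal E/4}\Pi^\alpha d\mathbb Q\le\prod_\ell C^{n_\ell}(\tau L^{\alpha/2})^{j_\ell}.\tag{6}$$
To see this, fix the marks, and hence $\mathcal E$, and integrate the vertices from last to first. Each sum over a parent gives at most $n_\ell(1+\mathcal E/n_\ell)^{\alpha/2}$. The ordered times give $\tau^{j_\ell}/j_\ell!$, and $n_\ell^{j_\ell}/j_\ell!\le e^{n_\ell}$. The remaining discrete choices give $C^{n_\ell}$. Finally,
$$(1+\mathcal E/j)^{\alpha j/2}e^{-\beta\mathcal E/(4L)}\le(CL)^{\alpha j/2}.$$

So histories with given sizes have total weight at most
$$e^{-\beta\mathcal E_0/8}\,C_0^{\,k+\sum_{\ell\ge1}|H_\ell|}\big(C_0/\sqrt L\big)^{n-k},\tag{7}$$
where $C_0\geq 2$ does not depend on $L$. Fix $L$ so that $C_0/\sqrt L\le1/32$ and the ghost series converges on a layer. Then fix $\kappa>0$ with $C_0^{\kappa L}\le2$.

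Let $\mathbb P$ be the following law on histories. Each particle has children at rate one, with independent marks, and the choices "stop, real or ghost" are uniform. We attach an independent lifetime, wall noise and set of choices to each stretch of a particle's life between two of its vertices.

On histories with $n$ particles, $d\mathbb Q\le C_L^nd\mathbb P$. By Cauchy–Schwarz and (6), a set $\mathcal A$ of histories with given sizes has weight at most
$$C_L^ne^{-\beta\mathcal E_0/8}\,\mathbb E[\Xi\mathbf 1_{\mathcal A}]^{1/2},\qquad \Xi=\epsilon^{m_0/3}e^{-RU-\beta\mathcal E/4}.\tag{8}$$

**Proposition 4.** *Let $k\le\kappa n/2$. Let $\mathcal A$ be the set of admissible histories with $n$ particles such that $\kappa n\le|H_\ell|\le\Lambda_\ell$ and (P) holds in all layers after $t_\ell$. For every $\theta>0$ and $\epsilon<\epsilon(\theta)$,*
$$\mathbb E[\Xi\mathbf 1_{\mathcal A}]\le\theta^n,$$
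*uniformly in $k,n,\ell,s$ and for almost all roots.*

*Proof of Proposition 3(a), given Proposition 4.* We claim that histories with given sizes have weight at most $\Gamma^k16^{-n}e^{-\beta\mathcal E_0/8}$. If $|H_\ell|<\kappa n$ for all $\ell\ge1$, this follows from (7). If $k>\kappa n/2$, it follows from (7) with $\Gamma$ large. Otherwise it follows from (8) and Proposition 4.

There are at most $(n+1)^{2L}$ choices of sizes. After enlarging $\Gamma$, histories with $n$ particles therefore have total weight at most
$$\Gamma^k4^{-n}e^{-\beta\mathcal E_0/8}.\tag{9}$$
Sum over $n\ge m$. ∎

## 5. The geometry of one family

A random vector $u$ is *$K$-spread on an event $\mathcal N$* if $1/K\le|u|\le K$ on $\mathcal N$ and
$$\mathbb P(\mathcal N,\ u/|u|\in B)\le K|B|\qquad\text{for all Borel }B\subset\mathbb S^2 .$$
Suppose $u$ is a nonvanishing $C^1$ function of parameters with bounded density, and its direction has rank two on a compact set. Then $u$ is spread on that set. The same holds, with a uniform constant, for all $C^1$-close functions.

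Consider a vertex whose parent has state $(x,v)$ with $|v|\le K_1$. *Age* means time elapsed since this vertex. Let $\epsilon d=\operatorname{dist}(x,\partial\Omega)$, and let $\epsilon\varsigma$ be the time at which the ray from $(x,v)$ hits the wall. The data $\mathbf p=(\epsilon,x,v,d,\varsigma)$ lie in a compact set, with $d,\varsigma\in[0,\infty]$.

**Lemma 5.** *Fix $\eta>0$ and a limit point $\mathbf p_0$ with $\epsilon=0$. Let the two spheres of an ordinary vertex evolve alone. There are $K_0$ and an event of probability at least $1-\eta$ such that, for every $K'$ and all $\mathbf p$ close enough to $\mathbf p_0$, the following hold on this event when the child lies in $\Omega$.*

- *There is no collision at ages in $[K_0\epsilon,K'\epsilon]$.*
- *On the part of the event where a collision has occurred earlier, both velocities at age $K_0\epsilon$, and their difference, are $K_0$-spread.*

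*Proof.* Dilate space and time by $1/\epsilon$. The domain converges locally in $C^2$ to a half-space with normal $\mathbf n$, or to $\mathbb R^3$. In the limit system we prescribe that, until its first collision, the parent moves straight up to time $\varsigma$ and is reflected there. This covers tangential or zero $v$.

The parameters are $\omega$, $v_*$ and the wall noise. Along a fixed sequence of transversal shocks, all quantities are analytic in them. Statements about rank are meant almost everywhere. We use the following fact: if the direction map of a surface has rank less than two on an open set, the surface contains a radial segment.

*Step 1: one collision.* Let sphere $e$ leave a fixed point with velocity $u\vartheta$, where $u>0$ is fixed and $\vartheta$ is a free direction. Suppose it hits sphere $o$, whose straight path is fixed. Write $q=x_e-x_o$ at departure, and put
$$w=u\vartheta-v_o,\qquad \nu=q+tw,\qquad a=(w\cdot\nu)\nu,\qquad\zeta=w-a,$$
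where $t$ is the flight time and $\nu$ is the collision normal. The outgoing velocities are $v_o+a$ and $v_o+\zeta$. The direction of $w$ has rank two, because a sphere contains no segment. In particular, grazing has probability zero.

*Case $|q|>1$.* Both $\nu$ and the direction of $\zeta-a$ are locally diffeomorphic images of the direction of $w$, as for any reflection in a convex mirror. Moreover, $w$ can be recovered from $a$, and also from $\zeta$:
$$\nu=-\frac a{|a|},\quad w=\frac{|a|(\nu-q)}{q\cdot\nu-1};\qquad\qquad t=-\frac{q\cdot\zeta}{|\zeta|^2},\quad\nu=\frac{q+t\zeta}{|q+t\zeta|},\quad w=\frac{\nu-q}t .$$
So each outgoing velocity describes a surface.

Suppose one of these surfaces contained a segment. The corresponding formula continues $w$ as a real meromorphic function along the whole line. The identity $|w+v_o|^2=u^2$ persists, and so does $w\cdot a=|a|^2$, respectively $w\cdot\zeta=|\zeta|^2$. These identities are incompatible at infinity. Hence both outgoing directions have rank two.

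*Case $|q|=1$.* The collision is immediate and $\nu=q$. Assume that $\nu$ has rank two in the earlier parameters.

As $\vartheta$ varies, $v_o+a$ describes a segment $P_{\nu^\perp}v_o+\lambda\nu$. Its Jacobian with respect to $\lambda$ and two suitable earlier parameters is a quadratic polynomial in $\lambda$. The leading coefficient is $\det(\partial_1\nu,\partial_2\nu,\nu)\ne0$.

The velocity $v_o+\zeta$ describes an open piece of a plane normal to $\nu$, and this plane turns with the earlier parameters. So both outgoing velocities have rank three. Their difference is a mirror image of $w$, so its direction has rank two.

*Step 2: induction over the shocks.* We show that, from the first collision on, each collision normal and the directions of $v_1$, $v_2$ and $v_1-v_2$ have rank two.

If the first collision occurs at time zero, then $\nu=\omega$. The case $|q|=1$ applies, with $e$ the child.

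Otherwise, the first collision almost surely occurs neither at time $\varsigma$ nor at the child's reflection. Indeed, the child's position at a fixed positive time has a density, and so do the time and place of its reflection. Extend the parent's current flight back to the start of the child's current flight. Since $t>0$, we have $|q|>1$, and Step 1 applies.

From then on, both velocities are almost surely transversal to the wall, and a reflection preserves the three rank conditions. Two collisions are separated by a reflection. We apply Step 1 with $e$ the sphere reflected last. For this it remains to check that contact at a reflection occurs only at the very instant of the preceding collision. In that case $\nu$ is the preceding normal, which has rank two. The other sphere is then off the wall, because $\nu\cdot\mathbf n\ne0$.

After a collision the distance increases until the first reflection, say of $e$. This proves the assertion for that reflection. If $|q|=1$ there, the spheres either collide at once or move apart until the next reflection.

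Suppose instead that $|q|>1$ and that $o$ reaches the wall a time $t$ later. Contact at that moment, for a set of $\vartheta$ of positive measure, would force $o$ to arrive at the reflection point of $e$, with $ut=1$. Then $|v_o|=|q|/t>u$. At the preceding collision, a time $t'\ge0$ before the reflection, the distance would have been at least $(t+t')|v_o|-t'u>1$. This is impossible.

Thus the order of shocks is unambiguous, except for simultaneous reflections of spheres that do not touch. Such reflections commute.

*Step 3: there are finitely many shocks.* Suppose not. The bounded quantity $(v_1+v_2)\cdot\mathbf n$ is unchanged by collisions and increases by at least $u\vartheta\cdot\mathbf n$ at a reflection. By the conditional Borel–Cantelli lemma, the speeds $u$ at reflections tend to zero.

The energy is constant and positive. So at each late reflection, the reflected sphere $e$ is slow and the other sphere $o$ is fast. After the next collision, one of them must again be slow. If it were $o$, then $e$ would recede almost radially at almost full speed, and would never be reflected or caught. Hence the roles eventually stay fixed.

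Let $\hat q$ be the unit vector from $e$ to $o$, and let $p=v_o\cdot\hat q$. In flight, $\dot p\ge c|\dot{\hat q}|$ as long as $|p|\le|v_o|/2$. At a collision the normal components are exchanged, so $p$ jumps up from $v_e^+\cdot\hat q$ to $v_e^-\cdot\hat q$. Both values tend to zero.

Therefore $p$ eventually increases to zero, $\hat q$ converges, and $v_e^-\cdot\hat q\le0$ at all late collisions. But $\hat q\cdot\mathbf n\ge0$ at each reflection of $e$. Almost surely, infinitely many of these reflections have $\vartheta\cdot\hat q\ge1/2$. This is a contradiction.

*Step 4.* Choose a compact set of parameters, of probability at least $1-\eta$, on which the shocks are bounded in number and time and all the above nondegeneracy conditions hold. By the implicit function theorem, the same shocks occur for $\mathbf p$ near $\mathbf p_0$, and the final velocities converge in $C^1$. No further collision occurs in a fixed interval of rescaled time. ∎

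### Families

Call the vertex *joint* if parent and child, left alone, collide at some age in $[0,t_*]$. Call it *single* otherwise.

The *family* of a single vertex consists of the child and its descendants. Its *free evolution* is the one in which the child starts with velocity $v_*$, all members move as ghosts, and none is stopped. This is a function of $\xi'$, the collection of the mark and all variables attached to these particles.

The family of a joint vertex also contains the parent and its later descendants. In its free evolution, the two spheres interact up to age $t_*$, and afterwards all members move as ghosts. This is a function of $\xi$, the corresponding larger collection of variables.

**Lemma 6.** *Given $K_1$ and $\eta>0$, there is $K$ such that, for small $\epsilon$, one can choose events $\mathcal N_{\rm single}\in\sigma(\xi')$ and $\mathcal N_{\rm joint}\in\sigma(\xi)$, measurably in the data of the vertex, with the following properties.*

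1. *With probability at least $1-\eta$, either the child is outside $\Omega$, or the event corresponding to the type of the vertex holds. In the latter case we call the family* regular.
2. *On either event, all vertices in the corresponding free evolution are ordinary. After age $t_*$, members touch only as parent and child at a vertex. From age $\sqrt\epsilon$ on, two members are within distance $D$ only if they are the parent and child of a vertex less than $\sqrt\epsilon$ earlier. They are then not tight, and that interval of length $\sqrt\epsilon$ contains no grid time.*
3. *Let $\gamma$ be a fixed $V$-Lipschitz curve, $V\ge1$. The probability that the event holds and that a member comes within $\epsilon$ of $\gamma$ at an age $\ge t_*$, or within $D$ at an age $\ge\sqrt\epsilon$, is at most $KV^5\epsilon^{1/K}$. Positions are compared at equal times.*

*Proof.* By a finite covering, it suffices to work near one limit point $\mathbf p_0$. In the joint case, start from the part of the event of Lemma 5 on which a collision has occurred. Provisionally ignore collisions between the two spheres after age $K_0\epsilon$.

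A *leg* is a straight flight. The first legs begin at age $K_0\epsilon$ in the joint case, and at age zero in the single case. Later legs begin at reflections, births and deflections at vertices.

After removing an event of arbitrarily small probability, all vertices are ordinary, all speeds are bounded, and there are at most $J$ legs. We may also assume that the velocity of each new leg is spread conditionally on the past, and so is its difference with the velocity of every other member. For the first legs this is meant unconditionally, and it follows from Lemma 5 or from the law of $v_*$. At a reflection, the vectors in question describe pieces of spheres. At a vertex, they have rank three in $(\omega,v_*)$. The constants are uniform by compactness of the set of current states.

Let $X$ be the path of a member, continued back through its ancestors. Alternatively, let $X$ be the difference of two such paths, with time counted from the vertex where they split. We claim that, on the event constructed so far, for $K_0\epsilon\le\delta\le s_0$,
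$$\mathbb P\big(\exists t\ge s_0:\ |X(t)-\gamma(t)|\le\delta\big)\le CV^5(\delta/s_0)^c.\tag{10}$$

By dyadic summation we may restrict to $t\in[s_0,2s_0]$. Put $\rho=(\delta/s_0)^{1/(J+1)}$, which we may assume is at most $1/4$. Let $0=r_0\le\dots\le r_{J+1}=t$ include the starting times of the legs of $X$, and set $a_i=t-r_i+\delta$.

Since $a_{J+1}\le\rho^{J+1}a_0$, some $i$ satisfies $a_{i+1}\le\rho a_i$. The corresponding piece has duration $r\ge a_{i+1}/(2\rho)\ge2\delta$. So it is a leg, and not the initial interval of length $K_0\epsilon$. At its end,
$$|X-\gamma|\le CVa_{i+1}\le CV\rho r.$$

This leg starts at time $r_i$ within $C\epsilon$ of a point $y$, and both $r_i$ and $y$ are known before its velocity is drawn. The velocity therefore lies within $CV\rho$ of the curve
$$r\mapsto\frac{\gamma(r_i+r)-y}{r},\qquad\delta\le r\le2s_0,$$
for one of $O(V^3)$ lifts of $\gamma$ to $\mathbb R^3$.

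Split the range of $r$ geometrically with ratio $1+\rho$. This covers the relevant bounded velocities by $C\rho^{-1}\log(1/\rho)$ balls of radius $CV\rho$ for each lift. Each ball has probability at most $C(V\rho)^2$. This proves (10), and hence property 3.

Apply (10) to the differences of paths, with $\gamma=0$ and $(\delta,s_0)=(K_0\epsilon,K'\epsilon)$, where $K'$ is large. Together with Lemma 5, this shows that the collisions we ignored have small probability.

Apply (10), with the same scales, to the undeflected child and the parent's unperturbed path, which is independent of $\xi'$. With Lemma 5, this shows that a first collision at an age in $[K_0\epsilon,t_*]$ has small probability.

Finally, apply (10) to the differences with $(\delta,s_0)=(D,\sqrt\epsilon)$. With probability $1-o(1)$, two paths stay farther apart than $D$ once a time $\sqrt\epsilon$ has passed since they split.

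It remains to control the time just after each later vertex. With probability $1-o(1)$, these vertices are more than $\sqrt\epsilon$ away from the other vertices and from the grid times. They also occur farther than $\epsilon^{1/4}$ from the wall. Indeed, the expected time that a leg spends in that boundary layer is at most
$$C\sup_y\int_{|z-y|\le C,\ \operatorname{dist}(z,\partial\Omega)\le2\epsilon^{1/4}}|z-y|^{-2}dz=o(1).$$
So after each later vertex, parent and child move straight apart for a time $\sqrt\epsilon$, with relative speed bounded below by a constant. Removing all these exceptional events gives properties 1 and 2. ∎

*Proof of Proposition 3(b).* By (9), it suffices to treat histories with a fixed number of particles. Draw the roots with density $ce^{-\beta\mathcal E_0/8}$. Outside an event of small probability, their positions are separated by a constant. Their velocities and the differences of their velocities are then spread, given the positions.

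The proof of Lemma 6 applies to these roots. It shows that, with probability $1-o(1)$ uniformly in $s$, all trees in all layers are free and all elements of $H_0$ are isolated. On this event, (P) forces $H_0\neq\emptyset$, so $\Xi\le\epsilon^{1/3}$. Integrate (8) over the roots. ∎

## 6. Proof of Proposition 4

We may assume $n\le\Lambda_\ell/\kappa$. Then $n$ is polylogarithmic, and it is smaller than the cutoffs of all layers after $t_\ell$. So the conclusion of (P) holds in these layers.

Since $\theta$ is arbitrary, we may discard a bounded number of events, each contributing at most $\theta^n$ to $\mathbb E[\Xi\mathbf 1_{\mathcal A}]$.

First discard $\{\mathcal E>K_2n\}$, with $K_2$ large. Stop the process if it becomes inadmissible, has produced more than $n$ particles, or has accumulated $\mathcal E>K_2n$. All speeds are then at most $V=\sqrt{K_2n}$.

### Step 1: real particles are rarely close

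Discard $\{U>R^{-1/2}\}$, on which $\Xi\le e^{-\sqrt R}\le\theta^n$. Let $U'$ be the total time during which some real pair is within distance $D$ without being tight.

Let $a(x)=\chi(x)\sqrt{D^2+|x|^2}$, where $\chi$ is a fixed even cutoff on the torus, equal to one near zero. Then $|\nabla a|\le C$ and $\nabla^2a\ge-C$ everywhere, while $\nabla^2a\ge c/D$ on $\{|x|\le D\}$. Summing over real particles, define
$$\mathcal M=\sum_{i<j}\nabla a(x_i-x_j)\cdot(v_i-v_j)+C_1n\sum_i\mathbf n(x_i)\cdot v_i .$$
We have $|\mathcal M|\le Cn^2V$. It changes in four ways.

- **Free flight.** Here
$$\dot{\mathcal M}\ge \frac cD\sum_{i<j}\mathbf 1_{|x_i-x_j|\le D}|v_i-v_j|^2-Cn^2V^2.$$
- **Collisions.** We have $\Delta v_i=-\Delta v_j=\lambda(x_i-x_j)$ with $\lambda\ge0$. Hence $\Delta\mathcal M\ge\lambda\epsilon^2(c/D-Cn)\ge0$.
- **Reflections.** The normal velocity increases on average by at least $\frac23|v|$. So the conditional mean of $\Delta\mathcal M$ is at least $(\frac23C_1-C)n|v|$, which is nonnegative for large $C_1$.
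- **Vertices and grid times.** There are at most $n+L$ of them, and each jump is at most $Cn^2V$.

By optional stopping, the conditional mean of the part of $U'$ remaining after any stopping time is at most $Cn^3V^2D/w_0^2\le\epsilon^{0.07}$. Repeated use of Markov's inequality gives $\mathbb P(U'>2j\epsilon^{0.07})\le2^{-j}$. We may therefore discard $\{U'>\epsilon^{0.01}\}$.

### Step 2: many disjoint families

Cut the layers into a bounded number of time intervals of length at most $\sigma$, called *windows*. Call a vertex *bad* if one of the following holds:

- two real particles are within distance $D$ just before it;
- it is within time $\sqrt\epsilon$ of a grid time or of the preceding vertex;
- its parent has speed greater than $K_1$;
- its parent took part in an earlier vertex in the same window.

Each particle has children at rate one. So the compensator of the number of bad vertices is at most
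$$n(R^{-1/2}+\epsilon^{0.01})+Cn^2\sqrt\epsilon+TK_2n/K_1^2+2\sigma n .$$
For any $\eta>0$, this is at most $\eta n$ when $K_1$ is large and $\sigma$ is small. The exponential inequality for counting processes bounds the probability of $\kappa n/8$ or more bad vertices by $(8e\eta/\kappa)^{\kappa n/8}$. Fix $K_1$ and $\sigma$ so that this event can be discarded.

Call a vertex *good* if neither it nor the next vertex is bad. No other vertex and no grid time occurs within time $\sqrt\epsilon$ after a good vertex. Since $Vt_*\ll D$, the parent and child of a good ordinary real vertex meet no third real particle up to age $t_*$.

At least $\kappa n/2$ elements of $H_\ell$ are not roots of the history. So at least $\kappa n/4$ of them are children of good vertices. One window contains $m=\lceil cn\rceil$ such vertices, where $c>0$ is now fixed.

At the cost of a constant factor, fix this window and condition on the past at its beginning. A good vertex in the window is the first vertex there of a particle present at the beginning. The families of these first vertices are disjoint. Their variables $\xi_i$ are independent of each other and of all remaining variables.

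Condition on the remaining variables, which include the times of these vertices. The parent's state at one of them depends only on the $\xi_i$ of earlier ones. Apply Lemma 6 successively, with a new small constant $\eta'$. The probability that $m/4$ or more of the selected families are irregular is at most $2^n(\eta')^{m/4}$, so we discard this event. We also discard $\{m_0\ge m/4\}$, on which $\Xi\le\epsilon^{m/12}$.

There remain $r\ge m/2$ regular families, each meeting $H_\ell$ and containing no isolated element of $H_0$.

### Step 3: each of these families is exposed

A family is *exposed* at the first age $\ge t_*$ at which a member and a non-member satisfy one of two conditions:

- both are real, and they are within distance $\epsilon$;
- the construction has reached $t_\ell$, and they are within distance $D$.

Until its exposure, a regular family follows its free evolution, apart from the stopping of members. It does not affect the path of any non-member.

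Suppose one of our $r$ families were never exposed. By property 2 of Lemma 6, every tree rooted at one of its members in a layer after $t_\ell$ would be free. Applying (P) layer by layer, we would find a member in $H_0$. That member would be farther than $D$ from all other elements of $H_0$, and so isolated. This is a contradiction.

### Step 4: exposures are unlikely

Order the $r$ families by exposure time. If a family is exposed by a member of another of these families, the latter is exposed no later.

For equal exposure times, form the graph of mutual exposures. Order each connected component so that every family but the first is adjacent to an earlier one. Then at least $r/2$ families are exposed by a particle that belongs to no later family. Call these families *marked*.

There are at most $(4n)^r$ choices for the ordered list, the types (single or joint) and the marked subset. Fix one such choice.

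For the $i$-th family in the list, let $\Sigma_i$ be the process built from the same variables but with families $i,i+1,\dots,r$ omitted. For a single vertex, this means that the child is not inserted. For a joint vertex, the parent is also removed at the vertex. Stop $\Sigma_i$ by the same rules as the original process.

The process $\Sigma_i$ is independent of the variables ($\xi'$ or $\xi$, according to type) of families $i,\dots,r$. On the event under consideration, it agrees with the true history, for all particles it contains, up to the exposure of family $i$. This is because the omitted families have not affected those particles before that time.

So $\Sigma_i$ determines the data of the vertex of family $i$. If $i$ is marked, the event in property 3 of Lemma 6 occurs for one of the at most $n$ paths of $\Sigma_i$. These paths are $V$-Lipschitz.

That event depends only on the variables of families $1,\dots,i$ and those outside the listed families. Given all of these except the variables of family $i$, its probability is at most $nKV^5\epsilon^{1/K}$. Integrating from the last family to the first, we bound the remaining probability by
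$$\sum_{r\ge cn/2}(4n)^r\big(nKV^5\epsilon^{1/K}\big)^{r/2}.$$
Since $n$ and $V$ are polylogarithmic, this is at most $\theta^n$ for small $\epsilon$. This proves Proposition 4, and completes the proof of Proposition 3. ∎

## 7. Proof of the theorem

We return to physical time. We first show by induction on $\ell$ that
$$\|F_k(s)-G_k(s)\|_{L^1}\le N^{-2\Lambda_{\ell+1}},\qquad s\in[t_\ell,t_{\ell+1}],\quad k\le\Lambda_{\ell+1}.\tag{11}$$
Write $t=t_\ell$. We may assume that $\|F_m(t)-G_m(t)\|_{L^1}\le N^{-2\Lambda_\ell}$ for $m\le\Lambda_\ell$. At $t=0$ this is trivial.

Fix a test function $\varphi$ of $k$ particles with $|\varphi|\le1$. Let $\Phi$ be its sum over ordered $k$-tuples of the auxiliary process at time $s$.

### A pathwise Duhamel formula

This is in the spirit of [PS2]. A *diagram* starts from an ordered $m$-tuple of particles at time $t$ and lets them evolve alone, with their own wall noise and clocks. The last label of the current tuple is discarded at an event involving another label of the tuple. This is repeated until $k$ labels remain. There are three ways to discard a label:

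- just after a collision, with sign $+$;
- just before a collision, with sign $-$;
- just before it would delete the other particle, with sign $-$.

No deletion may actually occur. The *value* of the diagram is the product of the signs times $\varphi$ at time $s$. Let $\Phi_m$ be the sum of these values, and let $\mathcal D_{k,m}$ be the number of diagrams. Then
$$\mathbb E\Phi_m=N^k\!\int\varphi\,\mathcal B_{k,m}(s-t)F_m(t),\qquad \mathbb E\mathcal D_{k,m}=N^k\!\int|\mathcal B|_{k,m}(s-t)F_m(t).\tag{12}$$

This is the usual BBGKY change of variables. Between discards, reverse the measure-preserving process. The absence of deletions gives $e^{-RU}$. At a collision, Lebesgue measure in flux coordinates is $\epsilon^2|(v-v_*)\cdot\omega|\,dt\,d\omega\,dv_*$ times Lebesgue measure for the remaining particles. Rings have intensity $R\,dt$. Each discarded label brings a factor $N$, and $N\epsilon^2=1$.

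The unused noise is independent of the configuration at time $t$. So (12) also holds on any event determined by that configuration, with $F_m(t)$ replaced by the correlation functions restricted to the event.

For a tuple $J$ and $r\in[t,s]$, let $\Psi_J(r)$ be the sum of the values of the diagrams started from the actual state of $J$ at time $r$. Set $\Psi_J(r)=0$ if a member of $J$ has been deleted. This function changes in only two ways.

- It loses the diagrams whose first discard occurs at time $r$.
- It jumps when an outside particle $i$ hits or deletes a member of $J$. By the choice of signs, this jump equals the amount that $\Psi_{(J,i)}$ loses at that instant.

Sum over $k\le|J|\le n$. All jumps cancel, except those of the second kind with $|J|=n$. Hence $\Phi-\sum_{m\le n}\Phi_m$ is a sum of values of diagrams with $n+1$ particles, each started at an actual event and discarding its last label there.

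The *backward cluster* of a particle at time $r$ is obtained by following it back to time $t$ and adding every particle that collides with one already followed. Extend each remainder diagram back to time $t$ along these actual collisions, with signs $+$. This extension is injective. So if all backward clusters have at most $q$ particles,
$$\Big|\Phi-\sum_{m\le n}\Phi_m\Big|\le\sum_{n<m\le(n+1)q}\mathcal D_{k,m}.\tag{13}$$

Next, apply the same identity to a set $B$ of particles evolving alone, with $n=|B|$, so that there is no remainder. It gives $\Phi(B)=\sum_{B'\subset B}\phi(B')$, where $\phi(B')$ is the sum of the values of the diagrams with label set $B'$. Möbius inversion gives $|\phi(B)|\le2^{|B|}|B|!$. Consequently, for symmetric $\psi$,
$$|\Phi_m|\le(2N)^m,\qquad\|\mathcal B_{k,m}\psi\|_{L^1}\le(2N)^m\|\psi\|_{L^1}.\tag{14}$$

### The induction step

Put $p=\Lambda_{\ell+1}\ge\log N$, $n=p^3$ and $q=p^5$. Then $(n+1)q\le\Lambda_\ell=p^{10}$.

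Let $\mathcal G_1$ be the event that, for every $m\le\Lambda_\ell$, no $m$-tuple at time $t$ lies in the set $\{F_m(t)>2|G_m(t)|\}$. The integral of $F_m(t)$ over this set is at most $2\|F_m(t)-G_m(t)\|_{L^1}$. Hence $\mathbb P(\mathcal G_1^c)\le4N^{-\Lambda_\ell}$. The correlation functions restricted to $\mathcal G_1$ are at most $2|G_m(t)|$.

Let $\mathcal G_2$ be the event that all backward clusters up to time $s$ have at most $q$ particles. At a collision, the new cluster is the union of the two previous ones. So if $\mathcal G_2$ fails, some cluster has size in $(q,2q]$. This cluster yields a diagram with one root. By (12) and Proposition 3(a),
$$\mathbb P(\mathcal G_1\setminus\mathcal G_2)\le CN2^{-q}.$$

On $\mathcal G_1\cap\mathcal G_2$, use (13), (12) and Proposition 3(a). On the complement, use (14). For $k\le p$ this gives
$$\Big\|F_k(s)-\sum_{m\le n}\mathcal B_{k,m}(s-t)F_m(t)\Big\|_{L^1}\le C^k2^{-n}+C(2N)^n\big(N^{-\Lambda_\ell}+N2^{-q}\big).$$

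By (14), replacing $F_m(t)$ by $G_m(t)$ costs at most $2(2N)^nN^{-2\Lambda_\ell}$. By Proposition 3(a), adding the terms $n<m\le\Lambda_\ell$ of (3) costs at most $C^k2^{-n}$. The total error is at most $2^{-p^3/2}\le N^{-2p}$. This proves (11).

### Conclusion

Proposition 3(a) gives $|G_2(s)|\le Ce^{-\beta(|v_1|^2+|v_2|^2)/8}$ for all $s\le T$. By (11), the expected number of deletions in the auxiliary process is
$$RN^2\int_0^T\!\!\int\mathbf 1_{\rm tight}F_2(s)\,ds\le CRN^2\big(D^3w_0^3+N^{-2\Lambda_L}\big)=O(\epsilon^{0.28}).$$

Drive the auxiliary process and the original one by the same initial data and wall noise. They coincide on $[0,T]$ with probability $1-O(\epsilon^{0.28})$. Hence $f_N^{(k)}-F_k\to0$ in $L^1$, uniformly in time.

In the same sense, $F_k-G_k\to0$ by (11), and $G_k-g^{\otimes k}\to0$ by (4) and Proposition 3(b). Finally, $g^{\otimes k}-f^{\otimes k}\to0$ by Lemma 1. The theorem follows. ∎
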